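\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\supp}{supp}
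\DeclareMathOperator*{\osc}{osc}

\title[Entropy dissipation without shocks]{Entropy dissipation without shocks:\\
the critical dimension for scalar balance laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether entropy solutions of $\partial_tu+\diverg f(u)=g$ dissipate entropy only on their jump set. In space dimension $d\geq6$ this fails for every smooth genuinely nonlinear flux: an arbitrarily small source, H\"older continuous with every exponent below one, can move all but an arbitrarily small part of the dissipation of a planar shock onto a compact set of continuity points. For the multidimensional Burgers flux the dimension is optimal, since no such example exists if $d\leq5$. Both results come from following the dissipation in the graph space, where each shock is described by a non-negative polynomial of degree at most $d+1$. Shocks can be broken up indefinitely precisely when the degree is allowed to reach seven.
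\end{abstract}

\maketitle

\section{Introduction}

A basic question about bounded entropy solutions of the scalar balance law
\begin{equation}\label{eqlaw}
\partial_tu+\diverg f(u)=g\qquad\text{in }\Omega\subset\R\times\R^d
\end{equation}
is where they lose entropy. Let $\nu$ be the dissipation measure of the entropy $u^2/2$, which locally controls that of every other smooth entropy, and define the \emph{jump set}
\[
J:=\Bigl\{x\in\Omega\colon\ \limsup_{r\to0}r^{-d}\nu(B(x,r))>0\Bigr\}.
\]
If $u$ has bounded variation, Vol'pert's chain rule gives the \emph{concentration property}
\begin{equation}\label{eqconc}
\nu(\Omega\setminus J)=0.
\end{equation}
Entropy solutions need not have bounded variation, however, and whether \eqref{eqconc} survives for genuinely nonlinear fluxes is a long-standing question, see \cite{DOW,DR} and the discussion in \cite{Sil}.

A short account of what is known is as follows. De Lellis, Otto \& Westdickenberg \cite{DOW} proved that $J$ is rectifiable and that $u$ has traces on it. For $d=1$ and $g=0$, \eqref{eqconc} is due to De Lellis \& Rivi\`ere \cite{DR} and, for all smooth fluxes, to Bianchini \& Marconi \cite{BM}. It was extended to solutions with finite entropy production by Marconi \cite{Mar}, and to measure sources by Ancona, Marconi \& Talamini \cite{AMT}. The one-dimensional answer is therefore insensitive to forcing. The analogue for the planar eikonal equation was recently obtained by Tan, Wang \& Wu \cite{TWW}. For $d\geq2$ and $g=0$, Silvestre \cite{Sil} showed that $u$ is continuous off $J$ and that $\nu$ vanishes off the \emph{closure} of $J$; see also \cite{BBM} for continuous solutions. The multidimensional problem is recorded as open in \cite{AMT}.

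Our main result is that, for balance laws, concentration fails from dimension six onwards.

\begin{alphtheorem}\label{thmA}
Let $d\geq6$ and let $f\in\C^\infty(\R;\R^d)$ be such that $f'',f''',\ldots,f^{(7)}$ are linearly independent at some point. Then there is a planar entropy shock $u_0$ with the following property. For every $\eps\in(0,1)$ and every ball $B\subset\R^{1+d}$ centred on the front of $u_0$, there exist a bounded entropy solution $u$ of \eqref{eqlaw} in $\R^{1+d}$ and a compact set $K\subset B$ such that
\begin{enumerate}[(i)]
\item $u=u_0$ and $g=0$ outside $B$;
\item $g\in\C^{0,\gamma}(\R^{1+d})$ for every $\gamma<1$, and $\|g\|_{\C^{0,1-\eps}}\leq\eps$;
\item $u$ is continuous at every point of $K$, so that $K\cap J=\emptyset$;
\item $\nu(K)\geq(1-\eps)\nu(B)>0$.
\end{enumerate}
\end{alphtheorem}

If $B\Subset\{t>0\}$, then $u$ is the Kru\v{z}kov solution of a forced Riemann problem. Since $\nu$ has zero $d$-dimensional density on $K$, its restriction to $K$ vanishes on every set of $\sigma$-finite $\Hcal^d$-measure. Thus $\nu$ is not concentrated on any countably $\Hcal^d$-rectifiable set.

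The hypothesis on $f$ holds for every smooth flux which is genuinely nonlinear, in the weak sense that no non-trivial linear combination of $1,f_1',\ldots,f_d'$ vanishes on an interval. Indeed, if the Wronskian of $f_1'',\ldots,f_6''$ vanished identically, these functions would be linearly dependent on some interval. The H\"older exponent is optimal, because a Lipschitz source and a $\BV$ datum produce a $\BV$ solution. The dimension is optimal too, as is shown by the \emph{Burgers flux}
\begin{equation}\label{eqburgers}
f(u)=\Bigl(\frac{u^2}{2},\frac{u^3}{3},\ldots,\frac{u^{d+1}}{d+1}\Bigr).
\end{equation}

\begin{alphtheorem}\label{thmB}
Let $d\leq5$, let $f$ be given by \eqref{eqburgers}, and let $g\in(\Lp^\infty\cap\W^{s,1})(\Omega)$ for some $s>0$. Then every bounded entropy solution of \eqref{eqlaw} satisfies \eqref{eqconc}.
\end{alphtheorem}

Hence \emph{the Burgers equation with H\"older forcing has the concentration property if and only if $d\leq5$}. We emphasise that the source in Theorem~\ref{thmA} is small but not zero, and that the unforced case in dimension $d\geq6$ is not decided here. Theorem~\ref{thmA} shows that no argument which is stable under small H\"older sources can prove concentration in that case.

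Both proofs work with the kinetic measure of Lions, Perthame \& Tadmor \cite{LPT}, a lift of $\nu$ to the graph space $\Omega\times\R$. A planar shock between states $\alpha<\beta$ dissipates at the level $v\in[\alpha,\beta]$ at a rate $P(v)\geq0$. For the Burgers flux, $P$ is a polynomial of degree at most $d+1$. Corrugating the front, in the manner of convex integration \cite{Gro}, decomposes $P$ into non-negative summands. If a summand has an interior zero, the corresponding facet can be split into two weaker shocks. Neither operation changes the total dissipation appreciably, and the question is whether they can make all shocks arbitrarily weak.

In degree seven they can. A fixed part of $P$ can be reduced to the form $(v-\alpha)^j(\beta-v)^{7-j}$, one of the two exponents is at least four, and a zero of order four can be pushed inwards by many small splittings. In degree six they cannot. Splitting a shock whose two ends were produced by earlier splittings requires three double zeros, and these force $P$ to be a square.

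This paper is organised as follows. Section~\ref{secprelim} collects facts about entropy solutions. The two operations on shocks are constructed in Section~\ref{secprofiles} and are iterated in Section~\ref{secfrag} to prove Theorem~\ref{thmA}. Section~\ref{secloc} reduces Theorem~\ref{thmB} to a quantitative statement on a fixed box, which is established in Section~\ref{secconc}.

\section{Preliminaries}\label{secprelim}

Throughout, $N:=d+1$, points of space-time are denoted by $x\in\R^N$, and $A(v):=(v,f(v))$, $a:=A'$. Equation \eqref{eqlaw} then reads $\diverg A(u)=g$. Oscillations are essential oscillations, and $u$ is called continuous at $x$ if $\osc_{B(x,r)}u\to0$ as $r\to0$.

\subsection{Entropy solutions}

Let $u$ and $g$ be locally bounded. We call $u$ an \textbf{entropy solution} with source $g$ if $\diverg A(u)=g$ and
\begin{equation}\label{eqmv}
m_v:=g\one_{\{u>v\}}-\diverg\bigl[(A(u)-A(v))\one_{\{u>v\}}\bigr]\geq0\qquad\text{for all }v\in\R.
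\end{equation}
This is equivalent to Kru\v{z}kov's definition \cite{Kru}, and is stable under locally bounded convergence of $(u,g)$ in $\Lp^1_{\mathrm{loc}}$. The \textbf{kinetic measure} is $m(\mathrm dx,\mathrm dv):=m_v(\mathrm dx)\dd v$, and $\nu=\int m_v\dd v$. Testing \eqref{eqmv} with a cut-off function, and noting that $m_v$ vanishes locally when $v$ lies outside the local range of $u$, we find
\[
\nu(B(x,r))\leq C\bigl(r^d+r^{d+1}\|g\|_\infty\bigr)\osc_{B(x,2r)}u,
\]
where $C$ depends on $f$ and the bound for $u$. In particular, points of continuity do not belong to $J$.

Suppose that $u$ is $\C^1$ on each side of a hypersurface $\{\Psi=0\}$ with $\nabla\Psi\neq0$, and has traces $u^-<u^+$ from $\{\Psi<0\}$ and $\{\Psi>0\}$ respectively. Suppose also that, at each point $x$ of the hypersurface,
\begin{equation}\label{eqoleinik}
P_x(v):=\nabla\Psi(x)\cdot\bigl(A(v)-A(u^+(x))\bigr)\quad\text{vanishes at $u^-(x)$ and is $\geq0$ on $[u^-(x),u^+(x)]$.}
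\end{equation}
These are the Rankine--Hugoniot and Ole\u{\i}nik conditions. Then $u$ is an entropy solution whose source is the pointwise expression $a(u)\cdot\nabla u$, and
\begin{equation}\label{eqshockm}
m_v=P_x(v)\one_{\{u^-<v<u^+\}}\,|\nabla\Psi|^{-1}\,\Hcal^d\llcorner\{\Psi=0\}.
\end{equation}
For bounded $u$ and $g$, compact submanifolds of codimension two are removable.

To estimate H\"older norms we use the following fact. If $g\in\C_c(\R^N)$ is $\C^1$ on $\{g\neq0\}$, then
\begin{equation}\label{eqholder}
[g]_{\C^{0,\gamma}}\leq C\sup_{\{g\neq0\}}|g|^{1-\gamma}|\nabla g|^\gamma,\qquad0<\gamma<1.
\end{equation}
This follows by estimating the Lipschitz constant of $|g|^{1/\gamma}\operatorname{sign}g$.

\subsection{Compactness}

In the rest of this section $f$ is the Burgers flux, so that $a(v)=(1,v,\ldots,v^d)$. These results are needed only for Theorem~\ref{thmB}. Differentiating \eqref{eqmv} in $v$ gives the kinetic equation
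\begin{equation}\label{eqkinetic}
a(v)\cdot\nabla\one_{\{u>v\}}=\partial_v\bigl(m-g\one_{\{u>v\}}\bigr).
\end{equation}
Velocity averaging (\cite[Theorem~A]{LPT}, \cite[Lemma~2.1]{TT}) therefore provides $s_0>0$ such that
\begin{equation}\label{eqaveraging}
|u|,|g|\leq\Lambda\text{ on }B(0,2)\qquad\Longrightarrow\qquad\|u\|_{\W^{s_0,1}(B(0,1))}\leq C(\Lambda).
\end{equation}
We also use Serre's inequality \cite{Ser}: if $T\in\Lp^1(\R^N;\R^{N\times N})$ is compactly supported, symmetric and positive semi-definite, and its row-wise divergence is a finite measure, then
\begin{equation}\label{eqserre}
\int(\det T)^{1/(N-1)}\dd x\leq C\bigl(|\diverg T|(\R^N)\bigr)^{N/(N-1)}.
\end{equation}
The next lemma combines the Liouville argument of \cite{DOW} with the De Giorgi iteration of \cite{Sil,SS}. We give the proof because a source is present.

\begin{lemma}\label{lemcompact}
Let $u_k$ be entropy solutions on open sets exhausting $\R^N$. Assume that, for every ball $B$,
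\[
\limsup_{k\to\infty}\|u_k\|_{\Lp^\infty(B)}<\infty,\qquad\|g_k\|_{\Lp^\infty(B)}\to0,\qquad\nu_k(B)\to0.
\]
Then $\osc_Bu_k\to0$ for every ball $B$.
\end{lemma}

\begin{proof}
By \eqref{eqaveraging} we may assume that $u_k\to U$ in $\Lp^1_{\mathrm{loc}}$. By \eqref{eqkinetic}, for almost every $v$ the set $\{U>v\}$ is invariant under translations along $a(v)$. Given $v'<v$, choose such levels $v>v_1>\cdots>v_N>v'$. Translating successively along $a(v_1),\ldots,a(v_N)$, which span $\R^N$, we see that every translate of $\{U>v\}$ is contained in $\{U>v'\}$ up to a null set. Hence $U$ is a constant $c$.

Fix $R,\eta>0$ and write $u=u_k$. Put $B_j:=B(0,R+2^{-j})$, $c_j:=c+\eta(1-2^{-j-1})$ and $Y_j:=|\{u>c_j\}\cap B_j|$. Let $\phi_j$ be a cut-off function between $B_{j+1}$ and $B_j$, and set
\[
S:=\one_{\{u>c_j\}}\int_{c_j}^ua\otimes a\dd v.
\]
Then $\det S=c_N(u-c_j)_+^{N^2}$ with $c_N>0$, and \eqref{eqmv} gives
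\[
\diverg S=a(u)g\one_{\{u>c_j\}}-a(c_j)m_{c_j}-\int_{c_j}^\infty a'(v)m_v\dd v.
\]
It also gives $\int\phi_j\dd m_v\leq C2^jY_j$ for $v\geq c_j$. Applying \eqref{eqserre} to $\phi_jS$ yields $Y_{j+1}\leq C^{j+1}Y_j^{N/(N-1)}$, with $C$ independent of $j$ and $k$. For large $k$ the number $Y_0$ is so small that $Y_j\to0$, and so $u_k\leq c+\eta$ on $B(0,R)$. The lower bound is obtained in the same way.
\end{proof}

Rescaling and arguing by contradiction, we obtain:

\begin{corollary}\label{cordensity}
For all $\Lambda,\eta>0$ there exists $L\geq1$ such that, if $r\leq1/L$, $|u|,|g|\leq\Lambda$ on $B(x,Lr)$ and $\osc_{B(x,r)}u\geq\eta$, then $\nu(B(x,Lr))\geq r^d/L$.
\end{corollary}

\subsection{Doubling of variables}

We retain the dissipation term in Kru\v{z}kov's argument \cite{Kru}. The resulting estimate says that little entropy is dissipated at the levels which $u$ attains nearby.

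\begin{lemma}\label{lemdoubling}
Let $u$ be a bounded entropy solution with $g\in(\Lp^\infty\cap\W^{s,1})(\Omega)$, $0<s\leq s_0$, and let $\Omega'\Subset\Omega$. For all small $h>0$ and every smooth probability density $\kappa$ supported in $B(0,h)$,
\[
\int\!\!\int_{\Omega'}\kappa(y-x)\dd m_{u(y)}(x)\dd y\leq Ch^s,
\]
where $C$ does not depend on $h$ or $\kappa$.
\end{lemma}

\begin{proof}
Let $\varphi(x,y):=\zeta(x)\kappa(y-x)$, where $\zeta\in\C_c^\infty(\Omega)$ and $\zeta\geq\one_{\Omega'}$. By \eqref{eqmv},
\[
\iint\varphi\dd m_{u(y)}(x)\dd y=\iint_{\{u(x)>u(y)\}}\nabla_x\varphi\cdot\bigl(A(u(x))-A(u(y))\bigr)+\varphi\,g(x)\dd x\dd y.
\]
The equation also gives $m_v=\diverg[(A(u)-A(v))\one_{\{u\leq v\}}]-g\one_{\{u\leq v\}}$. We test this with $\varphi(x,\cdot)$, let $v\uparrow u(x)$ and integrate in $x$, obtaining
\[
0\leq\iint_{\{u(x)>u(y)\}}\nabla_y\varphi\cdot\bigl(A(u(x))-A(u(y))\bigr)-\varphi\,g(y)\dd x\dd y.
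\]
Now add the two relations. Since $(\nabla_x+\nabla_y)\varphi=\kappa(y-x)\nabla\zeta(x)$, the right hand side is controlled by the local $\Lp^1$-moduli of continuity of $u$ and $g$ at scale $h$. These are $O(h^s)$ by \eqref{eqaveraging} and the hypothesis.
\end{proof}

\section{Shock profiles}\label{secprofiles}

In this section and the next, $f$ is as in Theorem~\ref{thmA}. We first describe planar shocks by their profiles, and then construct two ways of modifying a shock at the cost of a small source.

\subsection{Profiles and patches}

After translating the variable $v$, the vectors $A'(0),\ldots,A^{(7)}(0)$ are linearly independent. Choose $n_1,\ldots,n_7\in\R^N$ with $n_k\cdot A^{(j)}(0)=\delta_{jk}$ for $1\leq j,k\leq7$, and set
\[
V:=\operatorname{span}\{1,\,n_1\cdot A,\ldots,n_7\cdot A\}.
\]
For $P\in V$, let $n(P)\in\operatorname{span}\{n_k\}$ be determined by $P'=n(P)\cdot a$. For the Burgers flux one may take $V$ to be the space of polynomials of degree at most seven. In general, $V$ resembles this space near the origin:

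\begin{lemma}\label{lemcheb}
There are an open interval $I_*\ni0$ and a smooth Lipschitz function $W\colon I_*\times I_*^7\to[\frac12,2]$ such that, for every $z\in I_*^7$,
\[
\Pi_z(v):=W(v,z)\prod_{i=1}^7(v-z_i),\qquad v\in I_*,
\]
defines an element of $V$. Every element of $V$ with the zeros $z_1,\ldots,z_7$, counted with multiplicity, is a multiple of $\Pi_z$.
\end{lemma}

\begin{proof}
Writing square brackets for divided differences, consider the linear map
\[
P\mapsto\bigl(P[z_1],P[z_1,z_2],\ldots,P[z_1,\ldots,z_7],P^{(7)}(0)/7!\bigr)
\]
from $V$ to $\R^8$. It depends smoothly on $z$ and is invertible at $z=0$, hence also nearby. Let $\Pi_z$ be the preimage of $(0,\ldots,0,1)$. Newton's formula gives the factorisation with $W(v,z)=\Pi_z[z_1,\ldots,z_7,v]$, and $W(0,0)=1$.
\end{proof}

\begin{definition}
Let $I=[\alpha,\beta]\subset I_*$ with $\alpha<\beta$. A \textbf{profile} on $I$ is an element of the cone
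\[
\Ccal(I):=\{P\in V\colon\ P\geq0\text{ on }I,\ P(\alpha)=P(\beta)=0\},
\]
and its \textbf{mass} is $\int_IP$. It is \textbf{transversal} if $P'(\alpha)>0>P'(\beta)$, and \textbf{strict} if in addition $P>0$ on $(\alpha,\beta)$.

A ball $B$ with centre $x_B$ is a \textbf{patch} of an entropy solution $u$, with profile $P\in\Ccal(I)\setminus\{0\}$, if in $B$ we have $g=0$ and
\[
u=\alpha\ \text{ where }n(P)\cdot(x-x_B)<0,\qquad u=\beta\ \text{ where }n(P)\cdot(x-x_B)>0,
\]
and if $m_v(B)=P(v)$ for $v\in I$. A \textbf{packet} is a finite family of patches with the same interval and proportional profiles. Its profile is the sum of theirs.
\end{definition}

By \eqref{eqshockm}, the condition $m_v(B)=P(v)$ only normalises $P$, and the mass of $P$ is $\nu(B)$. Patches that appear together are always understood to have disjoint closures.

\begin{definition}
An \textbf{$\eps$-modification} of a patch $B$ with interval $I$ is an entropy solution $\tilde u$ in $B$, with source $\tilde g$, such that $\tilde u-u$ and $\tilde g$ have compact support in $B$,
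\[
\operatorname{dist}(\tilde u,I)\leq\eps,\qquad\tilde g\in\bigcap_{\gamma<1}\C^{0,\gamma},\qquad\|\tilde g\|_{\C^{0,1-\eps}}\leq\eps.
\]
We say that it \textbf{contains} a patch if the latter is a patch of $\tilde u$, compactly contained in $B$, whose interval lies in $I$.
\end{definition}

Packets are modified patch by patch. A finite succession of sufficiently small modifications, each applied to patches produced earlier, is again an $\eps$-modification. In the next two proofs the given patch $B$ is centred at $0$, and we write $n:=n(P)$ and $H:=n^\perp$.

\subsection{Corrugation}

\begin{lemma}\label{lemcorrugate}
Suppose that a patch has a strict profile $P=P_1+P_2$, where $P_1,P_2\in\Ccal(I)$ are transversal and not proportional. For every $\eps>0$ there is an $\eps$-modification containing packets with profiles $c_1P_1$ and $c_2P_2$, where $c_1,c_2\geq1-\eps$.
\end{lemma}

\begin{proof}
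\emph{Step 1: The front.} Set $t:=P_1'(\alpha)/P'(\alpha)\in(0,1)$ and $\xi:=n(P_1)/t-n(P_2)/(1-t)\neq0$. Then
\[
n+(1-t)\xi=\frac{n(P_1)}{t},\qquad n-t\xi=\frac{n(P_2)}{1-t},\qquad\xi\cdot a(\alpha)=0.
\]
Let $\psi\geq1$ be smooth and $1$-periodic with $-t\leq\psi'\leq1-t$. We arrange that, in each period, $\psi'=1-t$ on an interval of length close to $t$ and $\psi'=-t$ on an interval of length close to $1-t$. Let $\zeta\in\C_c^\infty(B)$ equal $\max\psi+1$ on a concentric ball $B'$ of nearly full radius. Finally, let $F\in\C^\infty(\R)$ satisfy $0\leq F'\leq1$, $F(r)=r$ for $r\leq-1$, and $F(r)=0$ for $r\geq1$. For small $\ell>0$ define
\[
\Psi(x):=n\cdot x+\ell\zeta(x)+\ell F\bigl(\psi(\xi\cdot x/\ell)-\zeta(x)\bigr).
\]
Then $\Psi=n\cdot x$ outside $\supp\zeta$, $\Psi=n\cdot x+\ell\psi(\xi\cdot x/\ell)$ in $B'$, and
\[
\nabla\Psi=F'\,(n+\psi'\xi)+(1-F')(n+\ell\nabla\zeta).
\]
Consequently, for every $x\in B$, the function $P_x:=\nabla\Psi(x)\cdot(A-A(\beta))$ is a convex combination of
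\[
P_1/t,\qquad P_2/(1-t),\qquad P+\ell\nabla\zeta(x)\cdot(A-A(\beta)).
\]
There is $c>0$ such that, for small $\ell$, all three functions have derivative at least $c$ on $[\alpha-c,\alpha+c]$, have derivative at most $-c$ on $[\beta-c,\beta]$, and are non-negative on $[\alpha+c,\beta-c]$. As $P_x(\alpha)=O(\ell)$, the function $P_x$ has a unique zero $u^-(x)$ near $\alpha$, and $P_x\geq0$ on $[u^-(x),\beta]$. By the Implicit Function Theorem,
\[
u^-(x)=\alpha+\ell\,U(x,\xi\cdot x/\ell,\ell),
\]
where $U$ is smooth up to $\ell=0$, is periodic in its second argument, and vanishes where $\nabla\zeta=0$.

\emph{Step 2: The source.} Since $\xi\cdot a(\alpha)=0$,
\[
g^-:=a(u^-)\cdot\nabla u^-=\ell\,a(u^-)\cdot\nabla_xU+\bigl(a(u^-)-a(\alpha)\bigr)\cdot\xi\;\partial_2U,
\]
and therefore $|\nabla^jg^-|\leq C\ell^{1-j}$ for $j\leq2$. We now correct $u^-$ so that the source vanishes on the front. Take $\chi\in\C_c^\infty(\R)$ with $\chi(0)=0$ and $\chi'(0)=1$, and put
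\[
z:=-\ell\,\chi(\Psi/\ell)\,\frac{g^-}{a(u^-)\cdot\nabla\Psi}.
\]
The denominator equals $P_x'(u^-)\geq c$, so $|\nabla^jz|\leq C\ell^{2-j}$ for $j\leq2$. Define $\tilde u:=u^-+z$ on $\{\Psi<0\}$ and $\tilde u:=\beta$ on $\{\Psi>0\}$. Since $z=0$ on the front, \eqref{eqoleinik} holds. The source vanishes on $\{\Psi>0\}$, and on $\{\Psi<0\}$ it is
\[
\tilde g=g^-+\bigl(a(u^-+z)-a(u^-)\bigr)\cdot\nabla u^-+a(u^-+z)\cdot\nabla z.
\]
This expression is zero on the front and satisfies $|\tilde g|\leq C\ell$, $|\nabla\tilde g|\leq C$. By \eqref{eqholder}, $\tilde u$ is an $\eps$-modification once $\ell$ is small.

\emph{Step 3: The packets.} In $B'$ we have $\tilde u\in\{\alpha,\beta\}$ and $\tilde g=0$. There the front is a graph over $H$ in the direction $a(\alpha)$. Because $a(\alpha)\cdot\nabla\Psi=a(\alpha)\cdot n$, projection along $a(\alpha)$ carries $|\nabla\Psi|^{-1}\Hcal^d$ to $|n|^{-1}\Hcal^d\llcorner H$. It also preserves $\xi\cdot x$, which is not constant on $H$. For small $\ell$, the flat facets on which $P_x=P_1/t$ thus occupy a proportion close to $t$ of this measure, and those on which $P_x=P_2/(1-t)$ occupy a proportion close to $1-t$. We cover most of each facet by finitely many small disjoint balls and apply \eqref{eqshockm}.
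\end{proof}

\subsection{Splitting}

\begin{lemma}\label{lemsplit}
Suppose that a patch has a transversal profile $P$ with exactly one zero $w\in(\alpha,\beta)$, and that $P''(w)>0$. For every $\eps>0$ there is an $\eps$-modification containing packets on $[\alpha,w]$ and on $[w,\beta]$ whose profiles are strict and at least $(1-\eps)P$ on these intervals.
\end{lemma}

\begin{proof}
We open a thin lens in the front and fill it with values close to $w$.

\emph{Step 1: The lens.} Fix $z_*\in I_*\setminus I$ and let $R=\pm\Pi_{(\alpha,w,\beta,z_*,z_*,z_*,z_*)}$, with the sign chosen so that $R>0$ on $(\alpha,w)$. Then $R<0$ on $(w,\beta)$ and $R'(w)<0$. Let $y$ be the orthogonal projection of $x$ onto $H$. Take concentric open discs $D'\Subset D\Subset B\cap H$ of nearly full radius, and put $\varrho(y):=r_D^2-|y|^2$, where $r_D$ is the radius of $D$. Choose $h,k\in\C^\infty(H)$, both vanishing outside $D$, such that
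\begin{itemize}
\item $h>0$ in $D$, $h=\text{const}+n(R)\cdot y$ near $\overline{D'}$, and $h=e^{-1/\varrho}$ near $\partial D$;
\item $k=0$ on $D'$, $k>0$ on $D\setminus\overline{D'}$, and $k$ is a constant multiple of $\varrho^{-2}h$ near $\partial D$.
\end{itemize}
We regard these as functions of $x$. Near $\overline{D'}$ we have $\nabla h=n(R)-c_*n$ for some $c_*\in\R$, and so $a(w)\cdot\nabla h=R'(w)<0$. Near $\partial D$ we have $|\nabla h|\leq C\varrho^{-2}h$. After multiplying $k$ by a large constant, it follows that
\[
\Delta:=P''(w)k-a(w)\cdot\nabla h\geq c\,(h+k)\qquad\text{in }D
\]
for some $c>0$. For small $\theta>0$ set
\[
\Psi_\pm:=n\cdot x\mp\theta h,\qquad w_\pm:=w\pm\theta k.
\]
The lens is $\{|n\cdot x|<\theta h\}$. Its faces are $\{\Psi_\pm=0\}$, and its traces on them will be $w_\pm$. As $P'(w)=0$,
\begin{equation}\label{eqDelta}
a(w_\pm)\cdot\nabla\Psi_\pm=\pm\theta\Delta_\pm,\qquad
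\Delta_\pm:=k\int_0^1P''(w\pm r\theta k)\dd r-a(w_\pm)\cdot\nabla h,
\end{equation}
and $\Delta_\pm=\Delta+O(\theta k)\geq\Delta/2$.

\emph{Step 2: Outside the lens.} We treat the side $\{\Psi_-<0\}$; the side $\{\Psi_+>0\}$ is symmetric. The function $P_y:=\nabla\Psi_-\cdot(A-A(w_-))$ tends to $P$ in $\C^2$ as $\theta\to0$, uniformly in $y$. It is thus strictly convex on a fixed neighbourhood of $w$, and $P_y'(w_-)<0$ for $y\in D$ by \eqref{eqDelta}. Hence $P_y$ has a simple zero $\alpha_\theta(y)$ near $\alpha$ and is positive on $(\alpha_\theta,w_-)$. This is \eqref{eqoleinik} for the lower face.

The function $\alpha_\theta-\alpha$ is $O(\theta)$ in $\C^3(H)$ and vanishes outside $D$. It also vanishes on $D'$, where $P_y=(1-c_*\theta)P+\theta R$. On $\{\Psi_-<0\}$ we define
\[
\tilde u:=\alpha+\chi(\Psi_-)\Bigl(\alpha_\theta-\alpha-\Psi_-\,\frac{a(\alpha_\theta)\cdot\nabla\alpha_\theta}{a(\alpha_\theta)\cdot\nabla\Psi_-}\Bigr),
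\]
where $\chi$ is a fixed cut-off function equal to $1$ near $0$, with support so small that the change takes place inside $B$. The denominator is close to $P'(\alpha)>0$. The source is $O(\theta)$ in $\C^1$ and vanishes on $\{\Psi_-=0\}$.

\emph{Step 3: Inside the lens.} Let $\tau:=n\cdot x/(\theta h)\in[-1,1]$. Take cubic polynomials $\sigma,\sigma_+,\sigma_-$ with
\[
\sigma(\pm1)=\pm1,\quad\sigma'(\pm1)=0,\qquad\sigma_\pm(1)=\sigma_\pm(-1)=0,\quad\sigma_\pm'(\pm1)=1,\quad\sigma_\pm'(\mp1)=0,
\]
and define
\[
\tilde u:=w+\theta k\,\sigma(\tau)+\theta h\bigl(c_+\sigma_+(\tau)+c_-\sigma_-(\tau)\bigr),\qquad c_\pm:=-\frac{a(w_\pm)\cdot\nabla k}{\Delta_\pm}.
\]
We have $\nabla\tau=(n-\theta\tau\nabla h)/(\theta h)$. On the faces, therefore, $\tilde u=w_\pm$ and $\nabla\tilde u=\pm\theta\nabla k+c_\pm\nabla\Psi_\pm$. By \eqref{eqDelta}, the source vanishes there.

Call a function of $(y,\tau)\in D\times[-1,1]$ \emph{tame} if it and each of its derivatives is bounded by some $C\varrho^{-q}$, uniformly in $\theta$. The functions $\nabla h/h$, $k/h$, $\nabla k/h$, $\Delta_\pm/h$ and $h/\Delta_\pm$ are tame. Hence $\tilde u=w+\theta hU$ with $U$ tame, and
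\[
\tilde g=\theta\,a(\tilde u)\cdot\nabla_y(hU)+\partial_\tau U\,\bigl(P'(w+\theta hU)-\theta\tau\,a(\tilde u)\cdot\nabla h\bigr).
\]
Since $P'(w)=0$, this is $\theta h$ times a tame function. It follows that
\[
|\tilde g|\leq C\theta h\varrho^{-q},\qquad|\nabla\tilde g|\leq C\varrho^{-q}
\]
for some $q$. The function $h$ vanishes to infinite order on $\partial D$, so $\tilde g$ is continuous in $B$, and \eqref{eqholder} gives $\|\tilde g\|_{\C^{0,\gamma}}\leq C_\gamma\theta^{1-\gamma}$ for each $\gamma\in(0,1)$. The rim $\partial D$ has codimension two. Thus $\tilde u$ is an $\eps$-modification for small $\theta$.

\emph{Step 4: The packets.} Over $D'$ the faces are flat, $\tilde g=0$, and $\tilde u$ takes only the values $\alpha,w,\beta$. The two shocks have the strict profiles $(1-c_*\theta)P+\theta R$ on $[\alpha,w]$ and $(1+c_*\theta)P-\theta R$ on $[w,\beta]$. Both are at least $(1-|c_*|\theta)P$. Orthogonal projection carries $|\nabla\Psi_\pm|^{-1}\Hcal^d$ to $|n|^{-1}\Hcal^d\llcorner H$, and we conclude by covering most of each flat face with small disjoint balls.
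\end{proof}

\section{Fragmentation of shocks}\label{secfrag}

We now combine the two operations into a single rule, and use it to break a strict shock into arbitrarily weak ones. A packet is called strict if its profile is.

\subsection{Cutting and erosion}

\begin{proposition}[Cutting]\label{propcut}
Suppose that a packet has a strict profile $P$ on $I=[\alpha,\beta]$. Let $Q\in\Ccal(I)$ satisfy $Q\leq P$ on $I$ and $Q(w)=0$ for some $w\in(\alpha,\beta)$. For every $\eps>0$ there is an $\eps$-modification containing strict packets of total mass at least $(1-\eps)\int_IP$. Among them are packets on $[\alpha,w]$ and on $[w,\beta]$ whose profiles are at least $(1-\eps)Q$.
\end{proposition}

\begin{proof}
Take $z_*\in I_*\setminus I$ and let $G=\pm\Pi_{(\alpha,\beta,w,w,z_*,z_*,z_*)}\in\Ccal(I)$. For $0<\eta\ll\eps'\ll\eps$, the profile $P_1:=(1-\eps')Q+\eta G$ satisfies the hypotheses of Lemma~\ref{lemsplit}, and $P_2:=P-P_1\geq\eps'P-\eta G$ is strict. Apply Lemma~\ref{lemcorrugate}, and then apply Lemma~\ref{lemsplit} to the packet whose profile is a multiple of $P_1$.
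\end{proof}

\begin{proposition}[Erosion]\label{properode}
There is $c_0\in(0,1)$ with the following property. For every $\eps>0$, every packet with a strict profile $P$ on $I$ has an $\eps$-modification containing strict packets of total mass at least $(1-\eps)\int_IP$, one of which has an interval of length at most $|I|/2$ and mass at least $c_0\int_IP$.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{propcut} finitely many times. We follow one packet and set aside all the others that are produced. The tolerance in each application is chosen after the number of applications is known, so that the accumulated losses are as small as we wish. Below, $c>0$ denotes constants that depend only on $f$.

\emph{Step 1: Reduction to real zeros.} The cone $\Ccal(I)$ is closed and pointed and lies in a six-dimensional space. Hence $P$ is a sum of at most six extreme elements, one of which, say $Q$, has mass at least $\frac16\int_IP$. If $Q$ had at most six zeros in $I$, counted with multiplicity, the elements $\tilde Q\in V$ sharing these zeros would form a space of dimension at least two. Each would satisfy $|\tilde Q|\leq CQ$ on $I$, contradicting extremality. So $Q$ is a multiple of $\Pi_z$ for some $z\in I^7$.

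Interior zeros have even order, so $Q$ has at most two distinct ones. After at most two cuts we reach a strict packet, with profile $\tilde P$ on an interval $[\alpha,\beta]\subset I$, such that
\[
\tilde P\geq Q/2\text{ on }[\alpha,\beta],\qquad\int_\alpha^\beta Q\geq\frac1{18}\int_IP,
\]
where $\alpha$ and $\beta$ are consecutive zeros of $Q$. On $[\alpha,\beta]$, each factor $|v-z_i|$ is a non-negative combination of $v-\alpha$ and $\beta-v$. Expanding the product and retaining the term of largest integral, we find $\mu>0$ and integers $j,k\geq1$ such that
\begin{equation}\label{eqbernstein}
j+k=7,\qquad\tilde P\geq\mu(v-\alpha)^j(\beta-v)^k\text{ on }[\alpha,\beta],\qquad\mu(\beta-\alpha)^8\geq c\int_IP.
\end{equation}
One of $j,k$ is at least four. The two cases are symmetric, and we assume that $k\geq4$.

\emph{Step 2: Moving the endpoint.} Let $\sigma:=(\beta-\alpha)/(2M)$ for a large integer $M$. For $\alpha<b\leq\beta$, let $Q_b=\pm\Pi_z$ be non-negative on $[\alpha,b+\sigma]$, where $z$ consists of
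\[
\alpha\ \ (j\text{ times}),\qquad b\ \ (\text{twice}),\qquad b+\sigma\ \ (k-2\text{ times}).
\]
The function $Q_\beta$ vanishes at $\alpha$ and $\beta$. As $\sigma\to0$, it converges in $\C^1$ to a function bounded by $2(v-\alpha)^j(\beta-v)^k$ on $[\alpha,\beta]$. Since $\tilde P$ is strict, \eqref{eqbernstein} gives $\tilde P\geq\frac\mu4Q_\beta$ on $[\alpha,\beta]$ once $M$ is large.

Because $k\geq4$, we have
\[
(r-\sigma)^2r^{k-2}\leq r^2(r+\sigma)^{k-2}\qquad\text{for }r\geq0.
\]
Taking $r=b-v$ and using the Lipschitz continuity of $W$, we obtain
\[
0\leq Q_{b-\sigma}\leq(1+C\sigma)Q_b\qquad\text{on }[\alpha,b].
\]
Moreover, $Q_{b-\sigma}$ vanishes at $\alpha$, $b-\sigma$ and $b$. Proposition~\ref{propcut} therefore turns a strict packet on $[\alpha,b]$ with profile at least $\mu'Q_b$ into one on $[\alpha,b-\sigma]$ with profile at least $\mu'(1+C\sigma)^{-2}Q_{b-\sigma}$.

After $M$ such cuts, $b$ is the midpoint of $[\alpha,\beta]$. Since $(1+C\sigma)^{2M}\leq e^{C|I_*|}$, the final profile is at least $c\mu(v-\alpha)^j(b-v)^k$. By \eqref{eqbernstein}, its mass is at least $c\int_IP$.
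\end{proof}

\begin{corollary}\label{corhalve}
For every $\eps>0$, every packet with a strict profile $P$ on $I$ has an $\eps$-modification containing strict packets of total mass at least $(1-\eps)\int_IP$, all of whose intervals have length at most $|I|/2$.
\end{corollary}

\begin{proof}
Let $\vartheta\in[0,1]$ be the largest number for which the statement holds, for all strict packets and all $\eps>0$, with $\vartheta-\eps$ in place of $1-\eps$. Apply Proposition~\ref{properode}, keep the distinguished packet, and apply the definition of $\vartheta$ to the others. This gives $\vartheta\geq c_0+(1-c_0)\vartheta$, so $\vartheta=1$.
\end{proof}

\subsection{The limit solution}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose any strict profile $P$ on an interval $I=[\alpha,\beta]\subset I_*$. Let $u_0$ equal $\alpha$ on $\{n(P)\cdot x<0\}$ and $\beta$ on $\{n(P)\cdot x>0\}$. The ball $B$ is then a patch of $u_0$ with a strict profile. Put $\eps_k:=2^{-k}\eps'$, where $0<\eps'\ll\eps$.

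Applying Corollary~\ref{corhalve} repeatedly, we obtain entropy solutions $u_k$ and finite families $\mathcal B_k$ of strict patches of $u_k$, with $\mathcal B_0=\{B\}$, such that:
\begin{itemize}
\item $u_k$ arises from $u_{k-1}$ by an $\eps_k$-modification of the patches in $\mathcal B_{k-1}$, and this modification contains the patches in $\mathcal B_k$;
\item the intervals of the patches in $\mathcal B_k$ have length at most $2^{-k}|I|$;
\item the total mass of $\mathcal B_k$ is at least $(1-\eps')\nu_0(B)$.
\end{itemize}
The sources $g_k$ satisfy $\|g_k-g_{k-1}\|_{\C^{0,1-\eps_k}}\leq\eps_k$. They converge in every $\C^{0,\gamma}$, $\gamma<1$, to a function $g$ satisfying (ii).

On a patch of $\mathcal B_k$, all $u_j$ with $j\geq k$ take values within $\eps_k$ of the interval of that patch. Outside these patches, $u_j=u_k$. Hence $u_j$ converges uniformly to an entropy solution $u$ with source $g$, which satisfies (i), and the oscillation of $u$ on each patch of $\mathcal B_k$ is at most $2^{-k}|I|+2\eps_k$.

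Let $K_k$ be the union of the closures of the patches in $\mathcal B_k$, and let $K:=\bigcap_kK_k$. Every point of $K$ lies in an open ball of each $\mathcal B_k$, which proves (iii). Since $\nu_j\to\nu$ weakly* and $K_k$ is compact,
\[
\nu(K)=\lim_{k\to\infty}\nu(K_k)\geq\lim_{k\to\infty}\limsup_{j\to\infty}\nu_j(K_k)\geq(1-\eps')\nu_0(B).
\]
Finally, $u-u_0$ has compact support in $B$, so integrating \eqref{eqmv} gives $\nu(B)=\nu_0(B)+\int ug\dd x$. This yields (iv) for $\eps'$ small enough.
\end{proof}

\section{Localisation in the graph space}\label{secloc}

From now on $f$ is the Burgers flux. The aim of this section is to magnify any dissipation off $J$ to unit size. As $u$ has small oscillation near such points, we must localise $m$ in $x$ and $v$ simultaneously, with a separate scale for $v$. Blow-ups of this kind are used for $\BV$ functionals by Rindler \& Shaw \cite{RS}. The scaling adapted to the Burgers flux appears in \cite{Sil}.

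Let $D_\lambda:=\operatorname{diag}(\lambda,\lambda^2,\ldots,\lambda^N)$ and $X_\lambda:=D_\lambda(-1,1)^N$. For an entropy solution on $X_8$ and $j\geq0$, define
\[
L_j(u):=2^{jN}\int m_{u(y)}\bigl(\{x\in[-2,2]^N\colon|x-y|_\infty\leq2^{2-j}\}\bigr)\dd y.
\]

\begin{proposition}\label{proploc}
Let $d\geq1$, and suppose that a bounded entropy solution with source in $(\Lp^\infty\cap\W^{s,1})(\Omega)$, $s>0$, violates \eqref{eqconc}. Then there are $\delta,s_1\in(0,1)$ such that, for every $\eps>0$, some entropy solution on $X_8$ satisfies
\begin{equation}\label{eqlocal}
|u|\leq8,\quad|g|\leq\eps,\quad\nu(X_1)\geq\delta,\quad\nu(J)\leq\eps,\quad L_j(u)\leq\eps2^{-s_1j}\ \text{ for all }j\geq0.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $s\leq s_0$. All scales $\lambda$ below are integer powers of two.

\emph{Step 1: Symmetries.} Define the unipotent matrix $\Lambda_v$ by $a(v+w)=\Lambda_va(w)$ for all $w$. The product $(x,v)\cdot(z,w):=(x+\Lambda_vz,v+w)$ makes $\R^N\times\R$ a group, and the maps $(x,v)\mapsto(D_\lambda x,\lambda v)$ are automorphisms. For $p=(x,v)$ put
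\[
X(p,\lambda):=x+\Lambda_vX_\lambda,\qquad U(p,\lambda):=X(p,\lambda)\times[v-\lambda,v+\lambda].
\]
The volume of $U(p,\lambda)$ is a constant times $\lambda^q$, where $q:=1+N(N+1)/2$. By left invariance and scaling, there is a power of two $C_0$ such that $U(p',\lambda')\subset U(p,C_0\lambda)$ whenever $U(p',\lambda')$ meets $U(p,\lambda)$ and $\lambda'\leq\lambda$. Vitali's covering lemma is therefore available for these boxes.

The function
\[
u_{p,\lambda}(z):=\lambda^{-1}\bigl(u(x+\Lambda_vD_\lambda z)-v\bigr)
\]
is an entropy solution with source $g(x+\Lambda_vD_\lambda z)$. Its kinetic measure is $\lambda^{-q}$ times the pull-back of $m$, and its jump set is the preimage of $J$.

There is a power of two $L\geq2$ with the following property:
\begin{equation}\label{eqimprove}
\begin{gathered}
\text{if }(0,0)\in\supp m,\quad|g|\leq L^{-1},\quad\nu(X_L)\leq L^{-1},\\
\text{and }|u|\leq R\text{ on }X_R\text{ for }R=2,4,\ldots,L,\quad\text{then }|u|\leq1\text{ on }X_1.
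\end{gathered}
\end{equation}
Otherwise, Lemma~\ref{lemcompact} would apply to a sequence of counterexamples with $L\to\infty$ and would give $\osc_{X_1}u\to0$. This is a contradiction, because $(0,0)\in\supp m$ forces $0$ to lie between the infimum and the supremum of $u$ on $X_1$. Set $\delta:=L^{-1-q}$.

\emph{Step 2: Stopping scales.} By Egorov's Theorem there is a compact set $E\subset\supp m$ with $m(E)>0$ such that $r^{-d}\nu(B(x,r))\to0$ uniformly for $(x,v)\in E$. Its projection onto $\Omega$ is compact and disjoint from $J$. For small $r>0$ consider $u^r(x):=u(rx)$, whose source is $O(r)$. Let $m^r$ and $E^r$ be the corresponding measure and set, so that $m^r(E^r)=r^{-d}m(E)$.

Fix $\lambda_0\geq2\|u\|_\infty$. For $p=(x,v)\in E^r$, let $\lambda(p)$ be the largest $\lambda\leq L\lambda_0$ with $m^r(U(p,\lambda))>\delta\lambda^q$, and let $\lambda(p):=0$ if there is none. The choice of $E$ ensures that $\sup_p\lambda(p)\to0$ as $r\to0$. We claim that
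\begin{equation}\label{eqgraphbound}
|u^r-v|\leq\lambda\ \text{ on }X(p,\lambda)\qquad\text{whenever }\lambda(p)\leq\lambda\leq L\lambda_0.
\end{equation}
This is trivial for $\lambda\geq\lambda_0$. For smaller $\lambda$ it follows by downward induction from \eqref{eqimprove} applied to $u^r_{p,\lambda}$, whose dissipation in $X_L$ equals $\lambda^{-q}m^r(U(p,L\lambda))\leq\delta L^q=L^{-1}$.

Take $\bar\lambda>0$ very small. Vitali's lemma provides finitely many $p_i=(x_i,v_i)\in E^r$, with $\lambda_i:=\max\{\lambda(p_i),\bar\lambda\}$, such that the boxes $U(p_i,8\lambda_i)$ are disjoint and the boxes $U(p_i,8C_0\lambda_i)$ cover $E^r$. By the maximality of $\lambda(p_i)$,
\[
r^{-d}m(E)\leq C\sum_i\lambda_i^q.
\]
By \eqref{eqgraphbound}, the disjoint boxes with $\lambda_i=\bar\lambda$ lie within vertical distance $16\bar\lambda$ of the graph of $u^r$, over a bounded set. They contribute at most $C(r)\bar\lambda$ to the sum. Choosing $\bar\lambda$ small and discarding them, we are left with
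\begin{equation}\label{eqsumlower}
\lambda_i=\lambda(p_i),\qquad\sum_i\lambda_i^q\geq cr^{-d},
\end{equation}
where $c>0$ is independent of $r$. The solutions $u_i:=u^r_{p_i,\lambda_i}$ satisfy $|u_i|\leq8$ on $X_8$ and $\nu_i(X_1)\geq\delta$, and their sources are $O(r)$. The open sets $X(p_i,8\lambda_i)$ are disjoint, since the graph of $u^r$ over each of them lies in $U(p_i,8\lambda_i)$.

\emph{Step 3: Selection of a box.} In the original variables, the sets $X(p_i,8\lambda_i)$ lie within distance $Cr$ of the projection of $E$. Writing $J_i$ for the jump set of $u_i$ in $X_8$, we deduce
\begin{equation}\label{eqsumjump}
\sum_i\lambda_i^q\,\nu_i(J_i)=o(r^{-d})\qquad\text{as }r\to0.
\end{equation}
Next, a change of variables gives
\[
\lambda_i^{q-1}L_j(u_i)\leq\int\!\!\int_{X(p_i,8\lambda_i)}\kappa_{i,j}(y-x)\dd m^r_{u^r(y)}(x)\dd y,
\]
where $\kappa_{i,j}$ is $8^N$ times the uniform probability density on $\Lambda_{v_i}D_{\lambda_i}[-2^{2-j},2^{2-j}]^N$. Divide the indices with $\lambda_i=\lambda$ into at most $C/\lambda$ classes, in each of which $|v_i-\bar v|\leq\lambda$ for some $\bar v$. Within a class, $\Lambda_{v_i}D_\lambda=\Lambda_{\bar v}D_\lambda\Lambda_{w_i}$ with $|w_i|\leq1$. Hence $\kappa_{i,j}\leq C\kappa$ for a single smooth probability density $\kappa$ supported in $B(0,C\lambda2^{-j})$. By Lemma~\ref{lemdoubling} and disjointness, the sum of $\lambda^{q-1}L_j(u_i)$ over the class is at most $Cr^{-d}(r\lambda2^{-j})^s$. Summing over the classes and over $\lambda\leq1$, we obtain
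\begin{equation}\label{eqsumloss}
\sum_i\lambda_i^qL_j(u_i)\leq Cr^{-d}r^s2^{-sj}.
\end{equation}
By \eqref{eqsumlower}, \eqref{eqsumjump} and \eqref{eqsumloss}, for small $r$ some index $i$ satisfies
\[
\nu_i(J_i)+\sum_{j\geq0}2^{sj/2}L_j(u_i)\leq\eps.
\]
This proves \eqref{eqlocal} with $s_1:=s/2$.
\end{proof}

\section{Concentration in low dimensions}\label{secconc}

It remains to exclude \eqref{eqlocal} when $d\leq5$. The smallness of $L_j$ forces the distribution of the dissipation over the levels $v$ to evolve, from one scale to the next, almost exactly by the two operations of Section~\ref{secprofiles}. We follow this evolution until a splitting occurs near a fixed level $v_0$.

\begin{proposition}\label{proprigid}
Let $d\leq5$ and $\delta,s_1\in(0,1)$. If $\eps>0$ is small enough, no entropy solution on $X_8$ satisfies \eqref{eqlocal}.
\end{proposition}

\begin{proof}
Assume \eqref{eqlocal}. We shall choose $\eta>0$ small in terms of $\delta$ and $s_1$, and then $\eps$ small in terms of $\eta$. Constants $C$ may depend on $\delta$ and $s_1$, and constants $C_\eta$ also on $\eta$. For polynomials $P$ of degree at most six we write $\|P\|:=\int_{-8}^8|P|$. Put
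\[
\tau_j:=(\eps2^{-s_1j})^{1/3},\qquad\kappa_j:=\tau_j^{1/2}.
\]

\emph{Step 1: A tree of polynomials.} The function $\phi(x):=\prod_i(1-|x_i|/2)_+$ satisfies
\[
\phi(x)=\sum_{k\in\{-2,0,2\}^N}\phi(k/2)\,\phi(2x-k).
\]
Iterating this identity gives $\phi=\sum_{|\omega|=j}c_\omega\phi_\omega$, where $\omega$ runs over the vertices of generation $j$ of a tree with root $\emptyset$. Each $\phi_\omega$ is a translate of $\phi(2^j\,\cdot)$, supported on a closed cube $Q_\omega$ of side $2^{2-j}$ which is contained in the cube of its parent. The coefficients $c_\omega$ that belong to a given cube add up to the value of $\phi$ at its centre, and so to at most $1$. Define
\[
p_\omega:=2^{-jd}c_\omega,\qquad M_\omega(v):=2^{jd}\int\phi_\omega\dd m_v,\qquad\rho_\omega(S):=2^{jN}|\{x\in Q_\omega\colon u(x)\in S\}|.
\]
By the definition of $L_j$,
\begin{equation}\label{eqloss}
\sum_{|\omega|=j}p_\omega\int M_\omega\dd\rho_\omega\leq L_j(u)\leq\tau_j^3.
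\end{equation}

The function $M_\emptyset$ is supported in $[-8,8]$ and has integral at least $2^{-N}\delta$. By \eqref{eqmv}, it differs by $O(\eps)$ from a $C$-Lipschitz function. There are thus constants $b,l>0$, depending only on $\delta$, and a level $v_0$ such that $M_\emptyset\geq b$ on $I_\emptyset:=[v_0-l,v_0+l]$. We assume that $2\eta\leq l$. Define
\[
P_\omega(v):=2^{jd}\int_{\{u>v_0\}}\nabla\phi_\omega\cdot(A(u)-A(v))+\phi_\omega g\dd x.
\]
This is a polynomial of degree at most $N\leq6$. By \eqref{eqmv}, we have $\|P_\omega\|\leq C$, $P_\omega(v_0)=M_\omega(v_0)$, and
\begin{equation}\label{eqMP}
|M_\omega-P_\omega|\leq C\rho_\omega(I)\quad\text{on every interval $I$ with }v_0\in I\subset[-8,8].
\end{equation}
Both $p_\omega M_\omega$ and $p_\omega P_\omega$ equal the sums of the same quantities over the children of $\omega$.

\emph{Step 2: The stopping rule.} We explore the tree from the root. Each visited vertex $\omega$ of generation $j$ carries an interval $I_\omega=[\alpha_\omega,\beta_\omega]\subset I_\emptyset$ such that
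\begin{equation}\label{eqinvariant}
[v_0-\eta,v_0+\eta]\subset I_\omega,\qquad\rho_\omega(I_\omega)\leq2^{N+1}\tau_j.
\end{equation}
It also carries labels $i^-,i^+\leq j$, which record when the two ends were last cut. At the root both labels are $0$, and \eqref{eqinvariant} follows from \eqref{eqloss}. By \eqref{eqMP} and \eqref{eqinvariant},
\begin{equation}\label{eqclose}
|M_\omega-P_\omega|\leq C_1\tau_j\qquad\text{on }I_\omega.
\end{equation}
Let
\[
Z_\omega:=\{w\in[\alpha_\omega+\kappa_j,\beta_\omega-\kappa_j]\colon P_\omega(w)\leq(C_1+1)\tau_j\}.
\]
Since $P_\omega\geq-C_1\tau_j$ on $I_\omega$, Taylor's formula at $w\pm\kappa_j$ shows that
\begin{equation}\label{eqdouble}
|P_\omega(w)|\leq C\kappa_j^2,\qquad|P_\omega'(w)|\leq C\kappa_j\qquad\text{for }w\in Z_\omega.
\end{equation}
We stop at $\omega$ in any of the following cases:
\begin{enumerate}[(a)]
\item $P_\omega\equiv0$;
\item $\int M_\omega\dd\rho_\omega>\tau_j^2$;
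\item some $w_\omega\in Z_\omega$ satisfies $|w_\omega-v_0|\leq2\eta$, $\ w_\omega-\alpha_\omega\geq\kappa_{i^-}^{1/4}$ and $\beta_\omega-w_\omega\geq\kappa_{i^+}^{1/4}$.
\end{enumerate}
Otherwise $\omega$ is called \emph{continuing}. Take $\eps$ so small that $\sum_j(\kappa_j+\kappa_j^{1/4})<\eta/10$. Then $v_0\notin Z_\omega$ for continuing $\omega$. We give its children the interval $I'$ which is the closure of the component of $[\alpha_\omega+\kappa_j,\beta_\omega-\kappa_j]\setminus Z_\omega$ containing $v_0$. An end of $I'$ that lies in $Z_\omega$ receives the label $j+1$. An end that does not lie in $Z_\omega$ keeps its old label.

We check that \eqref{eqinvariant} is preserved. On $I'$ we have $M_\omega\geq\tau_j$, so $\rho_\omega(I')\leq\tau_j$ by the failure of (b). This gives the second condition for the children. For the first, consider the right end. In each step one of three things happens: it moves by $\kappa_j$; it lands to the right of $v_0+2\eta$; or, by the failure of (c), it moves by less than $\kappa_{i^+}^{1/4}$ and its label increases. Along a branch, the moves of the first and third kinds add up to less than $\eta/10$. The right end therefore stays to the right of $v_0+\eta$. The left end is treated in the same way.

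\emph{Step 3: Vertices that are not stopped by \textup{(c)}.} If $u>v_0$ almost everywhere on $Q_\omega$, or if $u\leq v_0$ almost everywhere on $Q_\omega$, then $P_\omega\equiv0$. Moreover, $\rho_\omega(I_\omega)<4^N=\rho_\omega(\R)$. Hence $\osc_{Q_\omega}u\geq\eta$ for every continuing vertex. Corollary~\ref{cordensity}, together with $\nu([-3,3]^N)\leq C$, shows that generation $j$ contains at most $C_\eta2^{jd}$ such cubes. Since the weights of the children of $\omega$ add up to $2p_\omega$,
\begin{equation}\label{eqweights}
\sum_{\omega\text{ visited},\ |\omega|=j}p_\omega\leq C_\eta\qquad\text{for every }j.
\end{equation}
Let $W_j$ be the union of the cubes of the continuing vertices of generation $j$. These sets decrease, and their intersection lies in $J$, again by Corollary~\ref{cordensity}. Using \eqref{eqinvariant} and \eqref{eqclose}, we find
\[
\sum_{\omega\text{ continuing},\ |\omega|=j}p_\omega\|P_\omega\|\leq C_\eta\bigl(\nu(W_j)+\tau_j\bigr),
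\]
and this is at most $C_\eta\eps$ for some large $j=j_*$. By \eqref{eqloss}, the vertices of generation $j$ that satisfy (b) have total weight at most $\tau_j$. Let $\Scal$ be the set of vertices of generation at most $j_*$ that are stopped by (c). We have shown that
\begin{equation}\label{eqdecomp}
P_\emptyset=\sum_{\omega\in\Scal}p_\omega P_\omega+R,\qquad\|R\|\leq C_\eta\eps^{1/3}.
\end{equation}

\emph{Step 4: Cut ends are almost double zeros.} Let $\Scal_1$ consist of those $\omega\in\Scal$ whose labels are both positive, and let $\Scal_0:=\Scal\setminus\Scal_1$. For $\omega\in\Scal_1$ of generation $j$, put
\[
e_\omega:=\kappa_j^{1/4}+\frac{|P_\omega(\alpha_\omega)|+|P_\omega'(\alpha_\omega)|}{\kappa_{i^-}^{3/4}}+\frac{|P_\omega(\beta_\omega)|+|P_\omega'(\beta_\omega)|}{\kappa_{i^+}^{3/4}}.
\]
We claim that
\begin{equation}\label{eqerrors}
\sum_{\omega\in\Scal_1}p_\omega e_\omega\leq C_\eta\sum_{j\geq0}\kappa_j^{1/4}\leq C_\eta\eps^{1/24}.
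\end{equation}
The first term of $e_\omega$ is handled by \eqref{eqweights}. By symmetry it suffices to treat the third.

Let $i:=i^+$, and let $\omega'$ be the ancestor of generation $i-1$ at which the right end was last cut, at a point $w'\in Z_{\omega'}$. Put $\Sigma_i:=\sum_{j'\geq i}\kappa_{j'}$, which is comparable to $\kappa_i$, and
\[
T:=[w'-2\Sigma_i,\,w'-\Sigma_i].
\]
This interval depends only on $\omega'$. By \eqref{eqclose} and \eqref{eqdouble}, $M_{\omega'}\leq C\kappa_i^2$ on $T$. Since its label has not changed, $\beta_\omega\in[w'-\Sigma_i,w']$, and so $T\subset I_\omega$. The equivalence of norms on polynomials, rescaled to $T$, gives
\[
|P_\omega(\beta_\omega)|+|P_\omega'(\beta_\omega)|\leq\frac{C}{\kappa_i}\Bigl(\frac1{|T|}\int_TM_\omega\dd v+\tau_j\Bigr).
\]
The functions $M_\omega$ are non-negative and additive, so the sum of $p_\omega M_\omega$ over the stopped descendants of $\omega'$ is at most $p_{\omega'}M_{\omega'}$. Summing over $\omega'$, and using \eqref{eqweights} and $\kappa_j\leq\kappa_i$, we bound the contribution of the third term by
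\[
C_\eta\sum_i\kappa_i^{-7/4}\kappa_i^2+C_\eta\sum_j\kappa_j^{-7/4}\tau_j.
\]
This proves \eqref{eqerrors}.

\emph{Step 5: Three double zeros make a square.} For $\omega\in\Scal_1$, let $H_\omega$ be the polynomial of degree at most five that agrees with $P_\omega$ to first order at $\alpha_\omega$, $w_\omega$ and $\beta_\omega$. We have $\beta_\omega-\alpha_\omega\geq2\eta$. Hence the Hermite basis polynomials belonging to each of these nodes have norm at most $C_\eta$ times the inverse cube of its distance to the nearest other node. By (c) and \eqref{eqdouble}, it follows that $\|H_\omega\|\leq C_\eta e_\omega$. Now we use that $\deg P_\omega\leq6$: for some $\mu_\omega\in\R$,
\[
P_\omega=H_\omega+\mu_\omega(v-\alpha_\omega)^2(v-w_\omega)^2(v-\beta_\omega)^2.
\]
Since $P_\omega\geq-C_1\tau_j$ on $[v_0-\eta,v_0+\eta]$, we have $\mu_\omega\geq-C_\eta e_\omega$. Thus $P_\omega\geq-C_\eta e_\omega$ on all of $[-8,8]$, and
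\begin{equation}\label{eqsquare}
\|P_\omega\|\leq\int_{-8}^8P_\omega\dd v+C_\eta e_\omega\qquad\text{for }\omega\in\Scal_1.
\end{equation}

If $\omega\in\Scal_0$, one end has never been cut, so $|I_\omega|\geq l/2$. Then $\|P_\omega\|\leq C(\int M_\omega\dd v+\tau_j)$ with $C$ independent of $\eta$, and therefore
\[
\sum_{\omega\in\Scal_0}p_\omega\|P_\omega\|\leq C\int M_\emptyset\dd v+C_\eta\eps^{1/3}\leq C+C_\eta\eps^{1/3}.
\]
Integrating \eqref{eqdecomp} over $[-8,8]$ shows that $\sum_{\Scal_1}p_\omega\int_{-8}^8P_\omega$ obeys a bound of the same form. Together with \eqref{eqerrors} and \eqref{eqsquare}, this gives
\[
\sum_{\omega\in\Scal}p_\omega\|P_\omega\|\leq C+C_\eta\eps^{1/24}.
\]

Finally, (c) and \eqref{eqdouble} imply that $|P_\omega(v_0)|\leq C\eta\|P_\omega\|+C\tau_j$ for $\omega\in\Scal$ of generation $j$. Evaluating \eqref{eqdecomp} at $v_0$, we arrive at
\[
b\leq P_\emptyset(v_0)\leq C\eta+C_\eta\eps^{1/24}.
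\]
Choosing first $\eta$ and then $\eps$ small yields a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If \eqref{eqconc} failed, Proposition~\ref{proploc} would provide solutions satisfying \eqref{eqlocal} with fixed $\delta,s_1$ and arbitrarily small $\eps$. For $d\leq5$ this contradicts Proposition~\ref{proprigid}.
\end{proof}

\end{document}
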